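\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The BGN method through singularities]{Convergence of the BGN method through singularities of curve-shortening flow, and its breakdown at cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We analyze the original piecewise linear Barrett--Garcke--N\"urnberg (BGN) method for the curve-shortening flow of an arbitrary closed rectifiable plane curve, on any time interval. The error with respect to the Altschuler--Grayson flow through singularities is bounded in terms of the time step $\tau$, the ratio $h/\sqrt\tau$, and the largest loss of length in one step. No regularity of the solution or of the mesh is assumed. With step halving and edge bisection, the method therefore converges for every initial curve. Without step-size control it can fail: for Jordan curves with a cusp we prove non-convergence whenever $\tau\ge ch^2$. The main tool is an approximate convexity of the modulus of the displacement, which controls the tangential motion without any bound on the curvature.
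\end{abstract}
\maketitle

\section{Introduction}

Curve-shortening flow prescribes only a normal velocity, so a parametric method must decide how its nodes move along the curve. The method of Barrett, Garcke and N\"urnberg (BGN) \cite{BGN07a,BGN07b,BGN20} leaves this decision to the discrete equations. The scheme is linear, shortens the curve for every time step, and tends to spread the nodes evenly. However, its mass form does not see tangential motion, and this is the main obstacle to its analysis.

Let $\Gamma_h$ be a closed polygon with longest edge $h$, and let $\bar n$ be the length-weighted average of the two edge normals at each node. One BGN step of size $\tau$ determines a continuous piecewise linear map $Y:\Gamma_h\to\R^2$ by
\begin{equation}\label{eq:BGN}
\int_{\Gamma_h}^h\frac{Y-\mathrm{id}}{\tau}\cdot\bar n\;\phi_h\cdot\bar n
+\int_{\Gamma_h}\partial_sY\cdot\partial_s\phi_h=0
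\end{equation}
for all such maps $\phi_h$, where the superscript $h$ denotes mass lumping. The new polygon is $Y(\Gamma_h)$. This is the original scheme with the curvature eliminated.

Error estimates were first obtained for methods with a different tangential motion, such as those in \cite{Dziuk,EF}. Bai and Li \cite{BL} proved convergence of a stabilized BGN method with elements of degree $k\ge2$. Bai \cite{Bai} reached $k=1$ for a stabilized method with a reversely weighted normal, with order $\tau+h^2$ for $\tau\le c_0h^2$. For \eqref{eq:BGN} itself, Rao \cite{Rao} proved a $W^{1,\infty}$ error bound of order $\tau+h$ when $h\le c\tau^2$, and Y.~Li \cite{Li1} proved order $h^2$ in the manifold distance when $\tau=h^2$. High-order elements on surfaces are treated in \cite{Li2}. These results concern smooth solutions before the first singular time. They do not apply to initial curves with corners, or to self-intersecting curves after a loop has collapsed.

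The purpose of this paper is to study \eqref{eq:BGN} with no assumption on the solution. The decisive quantity is the largest loss of length in a single step, denoted by $\eta$. We prove the following.
\begin{itemize}
\item For every closed rectifiable curve, through all singularities, the error is bounded by a power of $\eta+h/\sqrt\tau+\tau^{1/10}$. The constant depends only on the initial length and the final time (Theorem~\ref{thm:main}).
\item These quantities can always be made small by halving time steps and bisecting edges. The resulting algorithm takes only steps of the form \eqref{eq:BGN}, and it converges for every initial curve (Theorem~\ref{thm:adaptive}).
\item For Jordan curves and $h=o(\sqrt\tau)$, the condition $\eta\to0$ is necessary and sufficient for convergence (Theorem~\ref{thm:iff}).
\item The condition can fail. At a cusp, the method does not converge for any $\tau\ge ch^2$, a range that contains the regimes of both \cite{Rao} and \cite{Li1} (Theorem~\ref{thm:cusp}).
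\end{itemize}
To our knowledge, these are the first convergence results for the BGN method with rough data or past a singularity.

We now describe the main argument. Write $D=Y-\mathrm{id}$, and let $\delta$ be the energy dissipated in one step. The sum of $\delta$ over all steps is bounded. A Poincar\'e inequality gives at best $\|D\|_\infty^2\lesssim\delta+\tau$, which is just too weak: a tangential displacement of size $\sqrt\tau$ in every step changes the normal velocity by an amount of order one. For smooth curves, better bounds come from the elliptic equation for the tangential velocity \cite{HuLi,BL,Rao}. Its coefficients involve the curvature and its derivative, which we do not control.

Instead, we scale so that $\tau=1$, put $\rho=|D|$ and $P=\partial_sY$, and consider
\[
F=\frac{P\cdot D}{\rho}+\frac{(P\wedge D)^2}{2\rho^2(1+\rho^2)} .
\]
Where $\rho$ is large compared with the desired bound, and for a suitable orientation, $\partial_s\rho=F-1$ up to quadratic terms. Moreover, $\partial_sF$ is a sum of squares up to cubic terms and mesh errors. Thus $\rho$ is almost convex there, and a maximum principle yields, in the original units,
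\begin{equation}\label{eq:intro}
\|D\|_\infty^2\lesssim\delta^2+\bigl(h/\sqrt\tau+\tau^{1/10}\bigr)(\delta+\tau).
\end{equation}
This is the main new estimate. It leads to a discrete form of Brakke's inequality \cite{Brakke}, which we test with a squared distance function, as in \cite{AS}. We apply it on short time intervals starting at steps of moderate dissipation. The local errors add up without amplification, because the flow is a contraction for the area of homotopies. This contraction is known \cite{Perelman,ZOKA}, and the continuation through singularities is due to Altschuler and Grayson \cite{AG}; see also \cite{Deckelnick}. The role of $\eta$ resembles that of the energy convergence assumption in \cite{LS,LO}, but $\eta$ is computable and can be controlled by the algorithm.

The results have limits. The exponent in the error bound is small and has not been optimized. The positive results require $h=o(\sqrt\tau)$. For the adaptive algorithm we bound the number of time steps, but not the number of nodes. For fixed steps without refinement, $\eta$ and the edge lengths must be read off from the computation. In particular, we do not decide whether $\eta\to0$ always holds for initial curves with corners but no cusps.

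Section~\ref{sec:notation} fixes the notation and states the theorems. Section~\ref{sec:tan} proves \eqref{eq:intro}, and Section~\ref{sec:cons} contains the consistency analysis. The error bound is proved in Section~\ref{sec:conv}, and the other three theorems in Section~\ref{sec:control}. The appendix constructs the flow through singularities.

\section{Notation and the main results}\label{sec:notation}

\subsection{Closed curves and the homotopy area}
A closed curve is a Lipschitz map $\alpha:\T=\R/\mathbb Z\to\R^2$. Its length is $L(\alpha)$ and its winding number function is $W_\alpha$. We measure errors by
\[
\A(\alpha,\beta):=\inf_H\int_0^1\!\!\int_\T|\partial_\lambda H\wedge\partial_xH|\,dx\,d\lambda ,
\]
where $H$ ranges over all Lipschitz homotopies from $\alpha$ to $\beta$. This is a pseudometric. A homotopy whose image is a null set has zero area. Hence $\A$ is unaffected by reparametrizations of degree one and by the removal of a segment traversed forth and back. All constant curves are at distance zero from each other, and we denote any of them by $o$. Straight homotopies give
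\begin{equation}\label{eq:Aup}
\A(\alpha,\beta)\le\|\alpha-\beta\|_\infty\bigl(L(\alpha)+L(\beta)\bigr),\qquad \A(\alpha,o)\le L(\alpha)^2 .
\end{equation}
We also have the standard bounds
\begin{equation}\label{eq:Alow}
\|W_\alpha-W_\beta\|_{L^1(\R^2)}\le\A(\alpha,\beta),\qquad \operatorname{TV}(W_\alpha)\le L(\alpha),
\end{equation}
where $\operatorname{TV}$ is the total variation. In particular, for equally oriented Jordan curves, $\A$ dominates the manifold distance of \cite{ZJB}, the area of the symmetric difference of the enclosed regions.

\subsection{The flow through singularities}
The appendix obtains the following flow as a limit of the ramps of \cite{AG}.

\begin{proposition}\label{prop:flow}
There are maps $S_t$, $t\ge0$, on the set of closed curves, which fix constant curves and satisfy $S_0=\mathrm{id}$ and:
\begin{enumerate}
\item[(a)] $\A(S_t\alpha,S_t\beta)\le\A(\alpha,\beta)$ and $\A(S_tS_s\alpha,S_{t+s}\alpha)=0$;
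\item[(b)] $\A(S_s\alpha,S_t\alpha)\le L(\alpha)|t-s|^{1/2}$;
\item[(c)] if $\alpha_t$, $0\le t\le t_1$, is a smooth immersed curve-shortening flow, then $\A(S_t\alpha_0,\alpha_t)=0$.
\end{enumerate}
\end{proposition}

By (a), (b) and \eqref{eq:Aup}, property (c) remains true if $\alpha_t$ is smooth only for $t>0$ and converges uniformly to $\alpha_0$ with bounded length. Our proofs use no other property of $S_t$. Theorem~\ref{thm:adaptive} therefore also shows that these properties determine $S_t$ up to distance zero.

For a rectifiable Jordan curve $\gamma$, Lauer \cite{Lauer} constructs a flow $\Gamma_t$ that is smooth and embedded for small $t>0$ and converges to $\gamma$, uniformly and in length, as $t\to0$. It stays smooth and embedded until it shrinks to a point, with length tending to zero \cite{GH,Grayson}. We extend it by this point. Then $L(\Gamma_t)$ is continuous and $\A(S_t\gamma,\Gamma_t)=0$ for all $t\ge0$.

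\subsection{BGN computations}
We identify polygons with their parametrizations. Equation \eqref{eq:BGN} is the Euler--Lagrange equation of a nonnegative quadratic functional, so it always has a solution. Two solutions differ by a translation, and any of them may be used.

A \emph{BGN computation} consists of polygons $X^0,\dots,X^M$ with edges of positive length, and of time levels $0=t_0<\dots<t_M$. Let $Y^m$ be the result of the step \eqref{eq:BGN} from $X^m$ with size $\tau_m=t_{m+1}-t_m$. We require $X^{m+1}$ to arise from $Y^m$ by any number of the following operations, possibly none:
\begin{itemize}
\item inserting a node on an edge;
\item deleting a repeated node, or a node at which the polygon turns by exactly $\pi$.
\end{itemize}
These operations do not increase the length, and $\A(X^{m+1},Y^m)=0$. A polygon that has become a point is kept fixed. The usual method with constant steps and no remeshing is a special case. With $h_m$ the longest edge of $X^m$, define
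\begin{equation}\label{eq:param}
\tau=\max_{m<M}\tau_m,\qquad \eps=\max_{m<M}\frac{h_m}{\sqrt{\tau_m}},\qquad
\eta=\max_{m<M}\bigl(L(X^m)-L(Y^m)\bigr).
\end{equation}

\subsection{The main theorems}
We choose the unit of length so that all initial curves have length at most one, and we fix $T>0$. The constants $C$, and those implied by $\lesssim$, depend only on $T$ unless stated otherwise.

\begin{theorem}[Error bound through singularities]\label{thm:main}
For every closed curve $\gamma$ and every BGN computation with $L(X^0)\le1$ and $t_M\le T$,
\[
\max_{0\le m\le M}\A(X^m,S_{t_m}\gamma)\le\A(X^0,\gamma)+C\bigl(\eta+\eps+\tau^{1/10}\bigr)^{1/28}.
\]
\end{theorem}

No quasi-uniformity, lower bound on the edges, or embeddedness is required. If $L(\gamma)\le1$ and $X^0$ is inscribed in $\gamma$ with nodes at most $h$ apart along $\gamma$, then $\A(X^0,\gamma)\le2h$.

Given tolerances $\bar\tau,\bar\eps,\bar\eta\in(0,1]$, the \emph{adaptive BGN method} proceeds as follows at each time level.
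\begin{enumerate}
\item Delete repeated nodes and nodes at which the polygon turns by exactly $\pi$, until none is left.
\item Let $h$ be the longest edge. Among the step sizes $2^{-i}\bar\tau\ge(h/\bar\eps)^2$, $i=0,1,\dots$, take the largest for which \eqref{eq:BGN} shortens the polygon by at most $\bar\eta$, and perform this step.
\item If there is no such step size, bisect all edges longer than $h/2$ and return to (2).
\end{enumerate}

\begin{theorem}[Convergence for every initial curve]\label{thm:adaptive}
Start from any polygon of length at most one. The loop (2)--(3) always terminates, and the adaptive BGN method reaches time $T$ in at most $T/\bar\tau+4/\bar\eta+1$ steps. For every closed curve $\gamma$,
\[
\max_{t_m\le T}\A(X^m,S_{t_m}\gamma)\le\A(X^0,\gamma)+C\bigl(\bar\eta+\bar\eps+\bar\tau^{1/10}\bigr)^{1/28}.
\]
\end{theorem}

\begin{theorem}[Criterion for convergence]\label{thm:iff}
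Let $\gamma$ be a Jordan curve with $L(\gamma)\le1$. Consider a sequence of BGN computations whose initial polygons are inscribed in $\gamma$ with node spacing along $\gamma$ tending to zero. Suppose that $t_M\le T$, $t_M\to T$, $\tau\to0$ and $\eps\to0$. Then
\[
\max_m\A(X^m,\Gamma_{t_m})\to0\quad\Longleftrightarrow\quad\eta\to0 .
\]
In this case also $\max_m|L(X^m)-L(\Gamma_{t_m})|\to0$.
\end{theorem}

\begin{theorem}[Breakdown at cusps]\label{thm:cusp}
Let $\gamma$ be a Jordan curve with $L(\gamma)\le1$, parametrized by arclength. Suppose that $\gamma$ is $C^2$ on $[-s_*,0]$ and on $[0,s_*]$ for some $s_*>0$, and that $\gamma'(0-)=-\gamma'(0+)$. For every $c>0$ there are $c_*,h_*,t_*>0$ with the following property.

Let $X^0$ be inscribed in $\gamma$, with a node at $\gamma(0)$ and with nodes at most $h\le h_*$ apart along $\gamma$. If $\tau_0\ge ch^2$, then
\[
L(Y^0)\le L(\gamma)-c_* .
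\]
Moreover, for each $t\in(0,t_*)$ there is $c(t)>0$, independent of the computation, such that $\|W_{X^m}-W_{\Gamma_t}\|_{L^1}\ge c(t)$ for all $m\ge1$.
\end{theorem}

An example is the boundary of the region enclosed between three mutually tangent discs.

\section{Tangential stability}\label{sec:tan}

In this section and the next we consider one step, of size $\tau$, from a polygon $X$ of length $L\le1$ with longest edge $h$. All constants are absolute. We parametrize $X$ by arclength $s$, write a prime for $\partial_s$, and denote the $L^2$ norm by $\|\cdot\|$. Put
\[
\mu=X',\qquad n=\mu^\perp,\qquad D=Y-X,\qquad P=Y'=\mu+D',
\]
where $\perp$ is the rotation by $\pi/2$.

\subsection{The basic energy estimate}
The dual cell $C_j$ of node $j$ consists of the two adjacent half edges, and its length is $w_j\le h$. A bar denotes the average over each dual cell. Thus $\bar n=\bar\mu^\perp$ is the normal used in \eqref{eq:BGN}. If $P_j^\mp$ are the values of $P$ before and after node $j$, then \eqref{eq:BGN} reads
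\begin{equation}\label{eq:nodal}
P_j^+-P_j^-=w_j\kappa_j\bar n_j,\qquad \kappa_j:=\tau^{-1}D_j\cdot\bar n_j .
\end{equation}
We regard $\kappa$ as constant on dual cells, and define the dissipation
\[
\delta:=\tau\|\kappa\|^2+\|D'\|^2 .
\]

\begin{lemma}\label{lem:energy}
We have $\delta/2\le L(X)-L(Y)\le\delta$, and
\begin{equation}\label{eq:var}
\delta=-\int\mu\cdot D'=\max_V\frac{\bigl(\int\mu\cdot V'\bigr)^2}{\|V'\|^2+\tau^{-1}\sum_jw_j(V_j\cdot\bar n_j)^2},
\end{equation}
where $V$ ranges over the nonconstant finite element functions.
\end{lemma}

\begin{proof}
Let $\mathscr B$ be the symmetric bilinear form whose quadratic form is the denominator. The scheme says that $\mathscr B(D,V)=-\int\mu\cdot V'$ for all $V$, and $\delta=\mathscr B(D,D)$. The Cauchy--Schwarz inequality gives \eqref{eq:var}. For the first claim, integrate
\[
1+\mu\cdot D'\le|P|\le1+\mu\cdot D'+\tfrac12|D'|^2 .\qedhere
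\]
\end{proof}

In particular, the dissipations of a computation with $L(X^0)\le1$ satisfy
\begin{equation}\label{eq:sum}
\sum_m\delta_m\le2,\qquad \delta_m\le2\eta .
\end{equation}

\subsection{The averaged system}
Let $Q$ and $U$ be the continuous functions that are affine on each dual cell and agree with $P$ and $D$, respectively, at the edge midpoints.

\begin{lemma}\label{lem:avg}
Suppose that $h\le\theta\sqrt\tau$ with $\theta\le1$. Then
\begin{equation}\label{eq:sys}
Q'=\kappa\bar\mu^\perp,\qquad U'=Q-\bar\mu+r_1,\qquad U\cdot\bar\mu^\perp=\tau\kappa+r_2,
\end{equation}
where $\|r_1\|\le\theta\sqrt\delta$ and $\|r_2\|\le\theta\sqrt{\tau\delta}$. Moreover, $\|U'\|\le\|D'\|$, $\|D-U\|_\infty\le2\sqrt{h\delta}$, and
\begin{equation}\label{eq:close}
\|Q-\mu\|\le2\sqrt\delta,\qquad \int(1-|\bar\mu|^2)=\|\mu-\bar\mu\|^2\le4\delta .
\end{equation}
\end{lemma}

\begin{proof}
The first identity is \eqref{eq:nodal}. On $C_j$, the functions $P$, $\bar P$ and $Q$ take values in the segment $[P_j^-,P_j^+]$. They therefore differ by at most $h|\kappa|$, and $h\|\kappa\|\le\theta\sqrt\delta$. Since $U'=\overline{D'}=\bar P-\bar\mu$, this gives the bounds for $U'$ and for $r_1=\bar P-Q$. It also gives \eqref{eq:close}, because
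\[
Q-\mu=(Q-P)+D',\qquad \mu-\bar\mu=(P-\bar P)-(D'-\overline{D'}).
\]
Finally, on $C_j$ both $D$ and $U$ are within $\int_{C_j}|D'|$ of $D_j$. This bounds $D-U$, and shows that $r_2=(U-D_j)\cdot\bar n_j$ satisfies $\|r_2\|\le h\|D'\|$.
\end{proof}

\subsection{Approximate convexity of the displacement}

\begin{lemma}\label{lem:key}
There is an absolute constant $c_0>0$ with the following property. If $0<\theta\le1$ and
\begin{equation}\label{eq:hyp}
h\le\theta\sqrt\tau,\qquad\tau\le\theta^{10},\qquad\sqrt\tau\le L\le1,\qquad\delta\le c_0L,
\end{equation}
then $\|D\|_\infty^2\lesssim\delta^2+\theta(\delta+\tau)$.
\end{lemma}

\begin{proof}
Since $h\le\theta$, it suffices to prove the bound for $U$. Let $\Lambda\ge1$ be a large absolute constant and set $c_0=\Lambda^{-2}$. The implied constants below do not depend on $\Lambda$.

\emph{Step 1: scaling.}
Divide $s$, $U$ and $r_2$ by $\sqrt\tau$ and multiply $\kappa$ by $\sqrt\tau$. Then \eqref{eq:sys} holds with $\tau\kappa$ replaced by $\kappa$, on a circle whose length lies between $1$ and $\ell:=\tau^{-1/2}$. Note that $\ell\ge\theta^{-5}$. With $E=\delta/\sqrt\tau$ we have
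\[
\|\kappa\|^2+\|U'\|^2\le E,\qquad\|r_1\|,\|r_2\|\le\theta\sqrt E,\qquad\int(1-|\bar\mu|^2)\le4E .
\]
Put $\rho=|U|$ and $R=\max\rho=\rho(s_0)$. It is enough to rule out that
\begin{equation}\label{eq:contra}
R>\Lambda E\qquad\text{and}\qquad R^2>\Lambda^2\theta(1+E\ell).
\end{equation}
Assume \eqref{eq:contra}, and put $N=1+1/R$. Then $1/R\le\theta^{-1/2}$, and therefore
\begin{equation}\label{eq:small}
\frac{\sqrt E}{R}\le\frac{\theta^2}{\Lambda},\qquad
\frac{N\sqrt E}{R}\le2\theta,\qquad
\frac{N^2E}{R}\le\frac4\Lambda,\qquad
\sqrt{\theta E\ell}\le\frac R\Lambda .
\end{equation}

Let $I$ be the component of $\{\rho>R/2\}$ that contains $s_0$. If $I$ is an interval, then $R\le\int_I|U'|\le\sqrt{|I|E}$. Otherwise $I$ is the whole circle and $E/|I|=\delta/L$. In both cases,
\begin{equation}\label{eq:I}
|I|\ge1,\qquad E\le\Lambda^{-2}|I| .
\end{equation}
From now on, all integrals and norms are taken over $I$.

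\emph{Step 2: polar coordinates.}
Write
\[
e=U/\rho,\qquad Q=pe+be^\perp,\qquad\bar\mu=qe+\sigma e^\perp,\qquad a=U'\cdot e^\perp .
\]
Then $e'=ae^\perp/\rho$, and \eqref{eq:sys} becomes
\begin{align}
\sigma&=-(\kappa+r_2)/\rho,& b&=a-\kappa/\rho+r_3,&\rho'&=p-q+r_1\cdot e,\label{eq:pol1}\\
p'&=-\kappa\sigma+ab/\rho,& b'&=\kappa q-ap/\rho,\label{eq:pol2}
\end{align}
where $r_3=-r_2/\rho-r_1\cdot e^\perp$. Consequently,
\[
\|\sigma\|\lesssim\sqrt E/R,\qquad\|r_3\|\lesssim\theta N\sqrt E,\qquad\|b\|\lesssim N\sqrt E,\qquad\int|p'|\lesssim NE/R\lesssim1/\Lambda .
\]
Since $1-q^2=1-|\bar\mu|^2+\sigma^2$, we also have
\begin{equation}\label{eq:pq}
\int\bigl[(1-q^2)+(p-q)^2\bigr]\lesssim E+E/R^2\le N^2E .
\end{equation}
By \eqref{eq:small} and \eqref{eq:I}, the mean of this nonnegative integrand is $O(\Lambda^{-2})$. Hence $|p|=1+O(1/\Lambda)$ at some point of $I$. The bound on $\int|p'|$ extends this to all of $I$.

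The system is invariant under reversing $s$ and changing the signs of $Q,\bar\mu,\kappa,r_1,r_2$. We may therefore assume that $3/4\le p\le5/4$ on $I$. Then $0\le1-q\le(1-q^2)+4(p-q)^2$, as one sees by treating $q\ge0$ and $q<0$ separately. Thus \eqref{eq:pq} and \eqref{eq:pol2} give
\begin{equation}\label{eq:L2}
\int(1-q)\lesssim N^2E,\qquad\|1-q\|+\|1-p\|+\|b'\|\lesssim N\sqrt E .
\end{equation}
Since $|I|\ge1$, it follows that $\|b\|_\infty\lesssim\|b\|+\|b'\|\lesssim N\sqrt E$.

\emph{Step 3: an almost monotone quantity.}
Define
\[
f=\frac1{1+\rho^2},\qquad F=p+\tfrac12fb^2 .
\]
On $I$, the function $f$ is comparable to $(1+R)^{-2}=(NR)^{-2}$. Using \eqref{eq:pol2} and $(1-f)/\rho=f\rho$, we obtain
\[
F'=-\kappa\sigma+f(\rho a+\kappa)b+g_0,\qquad
g_0=fb\bigl[\kappa(q-1)+a(1-p)/\rho-f\rho\rho'b\bigr].
\]
Now insert the expressions for $\sigma$ and $b$ from \eqref{eq:pol1}. The mixed terms cancel:
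\[
\frac{\kappa^2}{\rho}+f(\rho a+\kappa)\Bigl(a-\frac\kappa\rho\Bigr)=f\rho(\kappa^2+a^2).
\]
Therefore
\begin{equation}\label{eq:F}
F'=f\rho(\kappa^2+a^2)+g,\qquad g=\kappa r_2/\rho+f(\rho a+\kappa)r_3+g_0 .
\end{equation}
The first two terms of $g$ have $L^1$ norm $O(\theta E/R)$. By \eqref{eq:L2}, the bracket in $g_0$ has $L^1$ norm $O(N^2E)$. With \eqref{eq:small}, we conclude that
\begin{equation}\label{eq:g}
\int|g|\lesssim\frac{\theta E}R+\frac{N\sqrt E}{(NR)^2}\,N^2E\lesssim\frac{\theta E}R .
\end{equation}
Furthermore, $\rho'=F-1+g_1$ with $g_1=(1-q)-\frac12fb^2+r_1\cdot e$, and
\begin{equation}\label{eq:g1}
\int|g_1|\lesssim N^2E+\theta\sqrt{E\ell}\lesssim R/\Lambda .
\end{equation}

\emph{Step 4: the case $I=(s_-,s_+)$.}
Suppose that $F(s_0)\ge1$. By \eqref{eq:F}, $F-1\ge-\int|g|$ on $(s_0,s_+)$. Hence \eqref{eq:g}, \eqref{eq:g1} and \eqref{eq:small} yield
\[
\frac R2=-\int_{s_0}^{s_+}\rho'\le\ell\int|g|+\int|g_1|\lesssim\frac R\Lambda .
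\]
If $F(s_0)\le1$, then $F-1\le\int|g|$ on $(s_-,s_0)$, and the same bound holds for $R/2=\int_{s_-}^{s_0}\rho'$. This is impossible for large $\Lambda$.

\emph{Step 5: the case where $I$ is the whole circle.}
Now $\int F'=0$, so \eqref{eq:F} and \eqref{eq:g} give $\int(\kappa^2+a^2)\lesssim N^2\theta E$. Therefore
\[
\int(|\kappa|+|a|)\lesssim N\sqrt{\theta E\ell}\le(1+R)/\Lambda .
\]
We also have $\int\bar\mu=\int\mu=0$, since the polygon is closed.

If $R\le1$, then $\int|Q'|\lesssim1/\Lambda$, so $Q\cdot e(s_0)\ge1/2$ everywhere. But \eqref{eq:sys} and \eqref{eq:I} give $|\int Q|=|\int r_1|\le|I|/\Lambda$, a contradiction.

If $R>1$, then $\int|e'|\lesssim1/\Lambda$, so
\[
\int q=\int\bar\mu\cdot(e-e(s_0))\lesssim|I|/\Lambda .
\]
But \eqref{eq:L2} and \eqref{eq:I} give $\int q\ge(1-C\Lambda^{-2})|I|$, again a contradiction.
\end{proof}

\section{Consistency analysis}\label{sec:cons}

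We next show that one step sweeps little area and approximately satisfies Brakke's inequality.

\begin{lemma}\label{lem:cons}
Assume \eqref{eq:hyp} and $\delta\le2\theta$. Then
\begin{equation}\label{eq:swept}
\|D\|_\infty^2\lesssim\theta(\delta+\tau),\qquad
\A(X,Y)\le\sqrt{\tau\delta}+C\sqrt\theta\,(\delta+\tau).
\end{equation}
Let $\phi\ge0$ be a $C^2$ function with $|\nabla\phi|\le2$ and $|\nabla^2\phi|\le2$ along the homotopy $X+\lambda D$, $0\le\lambda\le1$. Then
\begin{equation}\label{eq:brakke}
\int_Y\phi\le\int_X\bigl[\phi-\tau\nabla^2\phi(\mu,\mu)\bigr]+C\sqrt\theta\,(\delta+\tau).
\end{equation}
It suffices that $\phi$ be defined on a surface immersed in $\R^2$ to which this homotopy lifts.
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lem:key}. Hence each of
\[
\|D\|_\infty^2,\qquad\|D\|_\infty\sqrt\delta,\qquad h\sqrt\delta,\qquad\tau\sqrt\delta,\qquad\sqrt\tau\,\delta
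\]
is $O(\mathscr R)$, where $\mathscr R:=\sqrt\theta(\delta+\tau)$. On $C_j$ we have $D\cdot n-\tau\kappa=(D-D_j)\cdot n+D_j\cdot(n-\bar n)$. By \eqref{eq:close},
\begin{equation}\label{eq:normal}
\|D\cdot n-\tau\kappa\|\le(h+2\|D\|_\infty)\sqrt\delta\lesssim\mathscr R .
\end{equation}
The straight homotopy has area at most $\int(|D\cdot n|+|D||D'|)$. Since $\tau\|\kappa\|\le\sqrt{\tau\delta}$, this proves \eqref{eq:swept}.

Put $\varphi=\phi\circ X$ and $Z=\nabla\phi\circ X$. Taylor expansion and $\bigl||P|-1\bigr|\le|D'|$ give
\[
\int_Y\phi=\int\phi(X+D)|P|=\int\varphi|P|+\int Z\cdot D+O(\mathscr R).
\]
We have $|P|-1\le|P|^2-P\cdot\mu=P\cdot D'$. Since $P$ is constant on edges, \eqref{eq:nodal} yields
\[
\int P\cdot(\varphi D)'=-\tau\sum_jw_j\varphi_j\kappa_j^2\le0 .
\]
Therefore
\[
\int\varphi(|P|-1)\le-\int\varphi'\,P\cdot D=-\int(Z\cdot\mu)(\mu\cdot D)+O(\mathscr R).
\]
Adding these relations, and then using \eqref{eq:normal}, \eqref{eq:close} and $Q'=\kappa\bar n$, we obtain
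\begin{align*}
\int_Y\phi-\int_X\phi&\le\int(Z\cdot n)(D\cdot n)+O(\mathscr R)
=\tau\int Z\cdot Q'+O(\mathscr R)\\
&=-\tau\int Z'\cdot Q+O(\mathscr R)=-\tau\int Z'\cdot\mu+O(\mathscr R).
\end{align*}
This is \eqref{eq:brakke}, since $Z'\cdot\mu=\nabla^2\phi(\mu,\mu)$. Only values of $\phi$ along the homotopy were used.
\end{proof}

\section{The convergence proof}\label{sec:conv}

We now prove Theorem~\ref{thm:main}. By Proposition~\ref{prop:flow}(a), we may take $\gamma=X^0$. With the quantities \eqref{eq:param}, set
\[
\theta=\eta+\eps+\tau^{1/10},\qquad r=\theta^{1/7}.
\]
The error is always at most $\A(X^m,o)+\A(X^0,o)\le2$, so we may assume that $r$ is small. Note that $\sqrt\theta=r^{7/2}$ and $\tau\le r^{70}$.

Let $M_0$ be the first index with $L(X^{M_0})<r^{1/8}$, or $M_0=M$ if there is none. By \eqref{eq:sum}, Lemma~\ref{lem:cons} applies to every step $m<M_0$. We call such a step \emph{regular} if $\delta_m\le r^{-1/2}\tau_m$.

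\subsection{The error after a regular step}

\begin{lemma}\label{lem:local}
There is an absolute constant $c_1>0$ with the following property. If step $m$ is regular, $m<m'\le M_0$ and $t_{m'}-t_m\le c_1r^{3/2}$, then
\[
\A(X^{m'},S_{t_{m'}-t_m}X^m)\lesssim r^{7/4}.
\]
\end{lemma}

\begin{proof}
We shift time so that $t_m=0$.

\emph{Step 1: a smooth comparison flow.}
For $X=X^m$, Lemma~\ref{lem:avg} gives $\|Q'\|\le r^{-1/4}$ and $\|Q-\mu\|\le r^3$. Let $\alpha_0=X*\psi_r$, where $\psi_r$ is an even standard mollifier supported in $[-r,r]$. On an interval of length $2r$, the function $Q$ oscillates by $O(r^{1/4})$, and the mean of $|Q-\mu|$ is $O(r^{5/2})$. Hence $1/2\le|\alpha_0'|\le1$. Splitting $\mu=Q+(\mu-Q)$ also gives
\[
\|\partial_s^j\alpha_0\|_\infty\lesssim r^{5/4-j},\qquad j=2,3,4 .
\]
We can write $X-\alpha_0=\mu*\chi_r$, where $\chi_r$ is odd, bounded by one and supported in $[-r,r]$. Thus
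\begin{equation}\label{eq:moll}
\|X-\alpha_0\|_\infty\le r,\qquad\|X-\alpha_0\|\lesssim r^2\|Q'\|+r\|\mu-Q\|\lesssim r^{7/4}.
\end{equation}
In particular, the straight homotopy shows that $\A(X^m,\alpha_0)\lesssim r^{7/4}$.

Let $\alpha_t$ be the classical flow from $\alpha_0$. Denote its unit normal by $\mathbf n$ and its curvature by $k$, with the sign fixed by $\partial_t\alpha=-k\mathbf n$. Apply the maximum principle to $k_t=k_{ss}+k^3$ and to its first two arclength derivatives. For a suitable $c_1$, the flow exists for $t\le c_1r^{3/2}$, with
\[
|k|\le C_1r^{-3/4},\qquad|k_s|\lesssim r^{-7/4},\qquad|k_{ss}|\lesssim r^{-11/4}.
\]

\emph{Step 2: the test function.}
Let $\varrho=r^{3/4}/(2C_1)$. The map
\[
(x,d,t)\longmapsto\bigl(\alpha_t(x)+d\,\mathbf n(x,t),\,t\bigr)
\]
is a local diffeomorphism on the strip $\Sigma=\T\times(-\varrho,\varrho)\times[0,c_1r^{3/2}]$. It need not be injective, so we work on $\Sigma$ with the coordinates induced from $\R^2\times\R$. In these coordinates,
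\[
\nabla d=\mathbf n,\qquad\nabla^2d=\frac{k}{1+kd}\,(I-\mathbf n\otimes\mathbf n),\qquad
\partial_td=k,\qquad\partial_t^2d=k_t-\frac{d\,k_s^2}{1+kd},
\]
where $k$ and its derivatives are evaluated at $(x,t)$. Since $|kd|\le1/2$, the function $\phi=d^2/2$ satisfies
\[
|\nabla\phi|\le2,\qquad|\nabla^2\phi|\le2,\qquad|\partial_t\phi|\le1,\qquad|\partial_t^2\phi|\lesssim r^{-2}.
\]
For every unit vector $\xi$,
\begin{equation}\label{eq:super}
\partial_t\phi-\nabla^2\phi(\xi,\xi)=\frac{k^2d^2-(\xi\cdot\mathbf n)^2}{1+kd}\lesssim r^{-3/2}\phi .
\end{equation}
Paths and homotopies in $\R^2\times[0,c_1r^{3/2}]$ can be lifted to $\Sigma$ for as long as $|d|$ stays away from $\varrho$. Along a lifted path, $d$ changes by at most the spatial length plus $C_1r^{-3/4}$ times the elapsed time.

\emph{Step 3: induction.}
We claim that each $X^i$, $m\le i\le m'$, lifts to a closed curve in the slice $t=t_i$ of $\Sigma$, homotopic to the core $\{d=0\}$, with
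\begin{equation}\label{eq:ind}
\Phi_i:=\int_{X^i}\phi(\cdot,t_i)\le C_2r^{7/2}.
\end{equation}
For $i=m$, lift the straight homotopy from $\alpha_0$ and use \eqref{eq:moll}.

Suppose the claim holds up to some $i<m'$. Along $X^i$, the function $d$ is $1$-Lipschitz and $|d|<\varrho\le L(X^i)$. Hence $\max|d|^3\le8\Phi_i$, so $|d|\le2C_2^{1/3}r^{7/6}$. Move $X^i$ in time from $t_i$ to $t_{i+1}$, and then along the straight homotopy to $Y^i$. By \eqref{eq:swept}, this changes $d$ by $O(r^{7/2})$. For small $r$ we thus keep $|d|\le\varrho/2$, and the whole deformation lifts.

The passage from $Y^i$ to $X^{i+1}$ changes the curve only by removing segments traversed forth and back. It preserves the lift and its homotopy class, and it does not increase the integral of $\phi$. Apply \eqref{eq:brakke} to $\phi(\cdot,t_{i+1})$, followed by Taylor expansion in time and \eqref{eq:super}. Since $\tau r^{-2}\le\sqrt\theta$, we obtain
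\[
\Phi_{i+1}\le(1+Cr^{-3/2}\tau_i)\Phi_i+Cr^{7/2}(\delta_i+\tau_i),
\]
with $C$ independent of $C_2$. The discrete Gr\"onwall inequality and \eqref{eq:sum} give \eqref{eq:ind} for $i+1$, if $C_2$ is chosen large enough.

\emph{Step 4: conclusion.}
Write the lift of $X^{m'}$ as $(x(s),d(s))$. The homotopy $(x(s),\lambda d(s))$, $0\le\lambda\le1$, has area at most $3\int|d|\,ds$, because $1/2\le1+\lambda kd\le3/2$. By \eqref{eq:ind}, this is $O(r^{7/4})$. At $\lambda=0$ we obtain a reparametrization of $\alpha_{t_{m'}}$ of degree one. Thus $\A(X^{m'},\alpha_{t_{m'}})\lesssim r^{7/4}$. Finally, Proposition~\ref{prop:flow} gives
\[
\A(\alpha_{t_{m'}},S_{t_{m'}}X^m)\le\A(\alpha_0,X^m)\lesssim r^{7/4}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Fix $m\le M_0$, and go through the steps $0,\dots,m-1$ in order. If the current step is not regular, we \emph{skip} it. If it is regular, it starts a \emph{block}, namely the longest run of the remaining steps with total duration at most $c_1r^{3/2}$. Every block except possibly the last has duration at least $c_1r^{3/2}/2$. There are therefore $O(r^{-3/2})$ blocks.

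By \eqref{eq:sum}, the skipped steps have total duration $G\le2r^{1/2}$. By \eqref{eq:swept},
\[
\sum_{i\text{ skipped}}\A(X^i,X^{i+1})\le\sqrt{2G}+C\sqrt\theta\lesssim r^{1/4}.
\]
We compare with the exact flow, advancing it only during the blocks. Across a skipped step, the error grows by at most $\A(X^i,X^{i+1})$. Across a block, it grows by $O(r^{7/4})$, by Lemma~\ref{lem:local} and Proposition~\ref{prop:flow}(a). Hence
\[
\A(X^m,S_{t_m-G}X^0)\lesssim r^{1/4}+r^{-3/2}r^{7/4}\lesssim r^{1/4}.
\]
By Proposition~\ref{prop:flow}(b), replacing $t_m-G$ with $t_m$ costs at most $\sqrt G\lesssim r^{1/4}$.

If $m>M_0$, then $X^m$ and $X^{M_0}$ are within $r^{1/4}$ of $o$, by \eqref{eq:Aup}. The case already proved and Proposition~\ref{prop:flow}(a) give
\[
\A(S_{t_m}X^0,o)\le\A(S_{t_{M_0}}X^0,o)\lesssim r^{1/4}.
\]
So the error is $O(r^{1/4})$ for all $m$. Since $r^{1/4}=\theta^{1/28}$, the theorem follows. \qed

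\section{Step-size control and its necessity}\label{sec:control}

\subsection{Proof of Theorem~\ref{thm:adaptive}}
We first prove termination. Let $X$ be the polygon left after part (1) of the algorithm, and suppose that it is not a point. It consists of finitely many straight sides, and the two sides at each corner are not parallel. Bisection does not change the sides.

Consider a step on any refinement of $X$, with $h\le\sqrt\tau$ and with $3\sqrt\tau$ smaller than the shortest side. Fix a corner $z$ and an adjacent side with normal $n$. At the interior nodes of this side, $\bar n_j=n$. The dual cells of those within distance $3\sqrt\tau$ of $z$ have total length at least $\sqrt\tau$. Since $\sum_jw_j(D_j\cdot\bar n_j)^2\le\tau\delta$, one of these nodes satisfies $(D_j\cdot n)^2\le\sqrt\tau\,\delta$. Also $|D(z)-D_j|^2\le3\sqrt\tau\,\delta$. Hence
\[
|D(z)\cdot n|\le3\tau^{1/4}\sqrt\delta .
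\]
The two normals at $z$ are linearly independent, so $|D(z)|\le C_X\tau^{1/4}\sqrt\delta$, with $C_X$ independent of the refinement. By \eqref{eq:var},
\[
\delta=\sum_{\text{corners }z}D(z)\cdot\bigl(\mu(z+)-\mu(z-)\bigr)\le C_X'\tau^{1/4}\sqrt\delta .
\]
Thus $\delta\le\bar\eta$ for some sufficiently small step size $\tau_*=2^{-i}\bar\tau$, whenever $h\le\sqrt{\tau_*}$. By Lemma~\ref{lem:energy}, part (2) succeeds at the latest when $h\le\bar\eps\sqrt{\tau_*}$. Each pass through part (3) at least halves $h$, so the loop terminates.

Next, suppose that the accepted step has $\tau_m<\bar\tau$. Then the step $2\tau_m$ on the same mesh was rejected, so its dissipation exceeds $\bar\eta$. By \eqref{eq:var}, halving the step reduces the dissipation by at most a factor of two. The accepted step therefore shortens the polygon by more than $\bar\eta/4$. This can happen at most $4/\bar\eta$ times, which bounds the number of steps.

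Finally, $\tau\le\bar\tau$, $\eps\le\bar\eps$ and $\eta\le\bar\eta$ by construction. The error bound follows from Theorem~\ref{thm:main}. \qed

\subsection{Proof of Theorem~\ref{thm:iff}}
If $\eta\to0$, the errors tend to zero by Theorem~\ref{thm:main}. Conversely, assume that the errors tend to zero. Let $\mathcal L(t)=L(X^m)$, where $m$ is the last index with $t_m\le t$. We show that $\mathcal L(t)\to L(\Gamma_t)$ for each $t\in[0,T]$. Since $\mathcal L$ is monotone and the limit is continuous, the convergence is then uniform. This implies both $\eta\to0$ and the last assertion of the theorem.

At $t=0$ the convergence holds because the polygons are inscribed. For $t>0$, \eqref{eq:Alow} and the lower semicontinuity of the total variation give $\liminf\mathcal L(t)\ge L(\Gamma_t)$. By continuity, it remains to prove that
\begin{equation}\label{eq:limsup}
\limsup\mathcal L(t'')\le L(\Gamma_{t'})\qquad\text{for }0<t'<t''\le T .
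\end{equation}

Pass to a subsequence that realizes the upper limit. By \eqref{eq:sum}, each sufficiently fine computation has a step in $[t',t'']$ with $\delta_m\le4\tau_m/(t''-t')$. We may assume that $t_m\to t$ and $L(X^m)\to L_*$. It suffices to show that $L_*>0$ implies $L_*=L(\Gamma_t)$.

For these steps, Lemma~\ref{lem:avg} shows that $\|Q'\|$ is bounded and $\|Q-\mu\|\to0$. If $\Gamma_t$ is not a point, the polygons stay in a bounded set, because their winding numbers converge. If $\Gamma_t$ is a point, we may translate them. A subsequence of their constant-speed parametrizations therefore converges in $H^1$ to a curve $\beta\in H^2$ of constant speed $L_*$, with $\A(\beta,\Gamma_t)=0$.

An immersed curve with square-integrable curvature starts a classical flow $\beta_s$, which is real analytic for small $s>0$ and converges to $\beta$ in $C^1$ as $s\to0$ \cite{Angenent}. By Proposition~\ref{prop:flow} and \eqref{eq:Alow}, $W_{\beta_s}=W_{\Gamma_{t+s}}$.

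Now consider a closed analytic curve $\zeta$, parametrized by arclength $x$. If two of its arcs meet infinitely often, then analytic continuation gives $\zeta(x+x_0)\equiv\zeta(x)$ or $\zeta(x_0-x)\equiv\zeta(x)$ for some $x_0$. The second identity would force $\zeta'(x_0/2)=0$. Thus $\zeta$ covers, possibly several times, a curve with only finitely many multiple points. Hence $\operatorname{TV}(W_\zeta)=L(\zeta)$.

It follows that $L(\beta_s)=L(\Gamma_{t+s})$. Letting $s\to0$ gives $L_*=L(\Gamma_t)$, which proves \eqref{eq:limsup}. \qed

\subsection{Proof of Theorem~\ref{thm:cusp}}
We test \eqref{eq:var} with a field that slides both branches away from the cusp. Here the constants may depend on $\gamma$. Define
\[
v(s)=\chi(s)\operatorname{sgn}(s)\,\gamma'(s),\qquad\chi(s)=(1-2|s|/s_*)_+ .
\]
Since $\gamma'(0-)=-\gamma'(0+)$, the field $v$ is Lipschitz across $s=0$. Let $V$ be the finite element function with value $v(s_j)$ at the node $\gamma(s_j)$.

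For small $h$, each edge on which $V\not\equiv0$ is a chord of one of the two $C^2$ arcs. Its length is at least half the corresponding arclength, and its direction differs from $\gamma'$ on that arc by $O(h)$. Consequently,
\[
\|V'\|^2\le C,\qquad|V_j\cdot\bar n_j|\le Ch .
\]
The second bound also holds at the cusp, where both adjacent edges are parallel to $v(0)$ up to $O(h)$. Since $\gamma'\cdot\gamma''=0$, we have
\[
\int\mu\cdot V'=\int\gamma'\cdot v'\,ds+O(h)=\int\operatorname{sgn}(s)\chi'(s)\,ds+O(h)=-2+O(h).
\]
By Lemma~\ref{lem:energy},
\[
L(X^0)-L(Y^0)\ge\frac{\delta_0}2\ge\frac1{C(1+h^2/\tau_0)}\ge\frac1{C(1+1/c)}=:c_* .
\]
Hence $L(Y^0)\le L(\gamma)-c_*$, and $\operatorname{TV}(W_{X^m})\le L(\gamma)-c_*$ for all $m\ge1$.

The set of functions with total variation at most $L(\gamma)-c_*$ is closed in $L^1$. For small $t>0$ it does not contain $W_{\Gamma_t}$, whose total variation is $L(\Gamma_t)>L(\gamma)-c_*$. We take $c(t)$ to be the distance from $W_{\Gamma_t}$ to this set. \qed

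\appendix
\section{The flow through singularities}

We prove Proposition~\ref{prop:flow}, following \cite{AG} for the regularization and \cite{Perelman} for the area estimate. For $\nu>0$ and a smooth closed curve $u_0$, let $u(t)=S_t^\nu u_0$ solve
\[
\partial_tu=\frac{\partial_x^2u}{\nu^2+|\partial_xu|^2},\qquad u(0)=u_0 .
\]
Up to tangential motion, this is the curve-shortening flow of the ramp $x\mapsto(u(x),\nu x)$ in $\R^2\times\R/\nu\mathbb Z$. Ramps evolve smoothly for all time \cite{AG}. By the maximum principle, $\max|u|$ and $\max|\partial_xu|$ do not increase.

Let $H$ be a smooth homotopy. Lift its curves to ramps and let all of them evolve. The area of the lifted homotopy is
\begin{equation}\label{eq:lifted}
\int_0^1\!\!\int_\T\bigl(|\partial_\lambda H\wedge\partial_xH|^2+\nu^2|\partial_\lambda H|^2\bigr)^{1/2}dx\,d\lambda=\int_0^1\!\!\int|\xi|\,ds\,d\lambda ,
\end{equation}
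where $\xi$ is the normal part of the $\lambda$-derivative of the ramps. Let $\vec k$ be their curvature vector. In the normal gauge, linearization of the flow gives
\[
\nabla_t^\perp\xi=(\nabla_s^\perp)^2\xi+(\xi\cdot\vec k)\vec k,\qquad\partial_t\,ds=-|\vec k|^2ds .
\]
For $\omega>0$, the function $z=(|\xi|^2+\omega)^{1/2}$ thus satisfies $\partial_tz\le\partial_s^2z+|\vec k|^2z$. Hence $\int z\,ds$ does not increase. Letting $\omega\to0$ shows that \eqref{eq:lifted} does not increase either.

Take all limits along a fixed free ultrafilter on the sequence $\nu=1/i$. For a closed curve $\alpha$, define
\[
S_t\alpha:=\lim S_t^\nu(\alpha*\psi_\nu).
\]
The limit exists in the uniform norm by the Arzel\`a--Ascoli theorem, and it is Lipschitz. Clearly $S_0=\mathrm{id}$ and constant curves are fixed.

Let smooth curves $\alpha^\nu$ and $\beta^\nu$ converge uniformly to $\alpha$ and $\beta$, with bounded lengths. Given a Lipschitz homotopy from $\alpha$ to $\beta$, attach straight homotopies at both ends and mollify. This produces smooth homotopies from $\alpha^\nu$ to $\beta^\nu$ whose lifted areas \eqref{eq:lifted} converge to the area of the given homotopy. Since the lifted area dominates the planar one,
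\begin{equation}\label{eq:contr}
\lim\A(S_t^\nu\alpha^\nu,S_t^\nu\beta^\nu)\le\A(\alpha,\beta).
\end{equation}
Together with \eqref{eq:Aup}, this gives the contraction property in (a). The semigroup property follows from \eqref{eq:contr} with $\alpha^\nu=S_s^\nu(\alpha*\psi_\nu)$ and $\beta^\nu=(S_s\alpha)*\psi_\nu$, which have the same limit.

The ramps starting from $\alpha*\psi_\nu$ have length at most $L(\alpha)+\nu$, and the space-time integral of $|\vec k|^2$ obeys the same bound. The area swept between times $s$ and $t$ is the space-time integral of $|\vec k|$. It is therefore at most $(L(\alpha)+\nu)|t-s|^{1/2}$, which proves (b).

Finally, let $\alpha_0$ be smooth and immersed. Regarded as curves in $\R^3$ that are periodic up to a translation, the initial ramps converge smoothly to $\alpha_0$. Classical solutions depend continuously on their initial data. Hence, after reparametrization, $S_t^\nu(\alpha_0*\psi_\nu)$ converges to $\alpha_t$ in $C^1$ for $t\le t_1$. This proves (c). \qed

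\end{document}
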